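\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Conjecture}[theorem]{Conjecture}
\newtheorem*{Definition}{Definition}
\numberwithin{equation}{section}

\def\G{\mathcal G}
\def\dvec{\boldsymbol d}
\def\D{\varDelta}
\def\eps{\varepsilon}
\def\ex{\mathrm e}
\def\Pr{\mathbb P}
\def\E{\operatorname{\mathbb E}}
\def\rng{\operatorname{rng}}
\def\Exp{\operatorname{Exp}}
\let\le=\leqslant
\let\ge=\geqslant

\title{A short proof of the sandwich theorem\\ for random graphs with near-regular degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gao, Isaev and McKay proved in 2019 that a uniformly random graph with a given
near-regular degree sequence can be sandwiched between two binomial random graphs.
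We give a short elementary proof of all parts of their theorem. It uses no asymptotic
enumeration, no spectral estimates and no long switchings. Most edges are placed by a
sequential coupling, which we analyse by letting two vertices trade neighbours. The
other edges are covered by a resampling argument that needs only crude upper bounds on
subgraph probabilities. With one more step, the method gives an asymptotically tight
sandwich whenever the degrees are $\omega(\log n)$. This reproves the Kim--Vu
conjecture, first established by Behague, Il'kovi\v{c} and Montgomery, and confirms
its conjectured extension to near-regular sequences.
\end{abstract}

\section{Introduction}

The binomial random graph $\G(n,p)$ has independent edges, and a great deal is known
about it. Much less tractable is $\G(n,\dvec)$, the uniformly random graph on $[n]$
with degree sequence $\dvec=(d_1,\ldots,d_n)$, even when all degrees are equal. Kim
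and Vu~\cite{KV} proposed to transfer results from the first model to the second by
trapping a random regular graph between two binomial random graphs of nearly the same
density. Gao, Isaev and McKay~\cite{GIM} extended the proposal to the following
sequences. Write $\D=\max_v d_v$ and $\rng(\dvec)=\max_v d_v-\min_v d_v$.

\begin{Definition}
A degree sequence $\dvec=\dvec(n)$ is \emph{near-regular} if
$\rng(\dvec)=o(\min\{\D,n-\D\})$.
\end{Definition}

A \emph{$(p_1,p_2)$-sandwich} for $\dvec$ is a coupling of $G^L\sim\G(n,p_1)$,
$G\sim\G(n,\dvec)$ and $G^U\sim\G(n,p_2)$ in which $G^L\subseteq G\subseteq G^U$
asymptotically almost surely (a.a.s.). We call it \emph{tight} if both $p_1$ and
$p_2$ are $(1+o(1))\D/n$.

\begin{Conjecture}[{\cite[Conjecture 1.4]{GIM}}]\label{con}
Every near-regular degree sequence with $\D\gg\log n$ has a tight sandwich.
\end{Conjecture}

The case $\rng(\dvec)=0$ is the sandwich conjecture of Kim and Vu. The main theorem
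of~\cite{GIM} gives a sandwich for every near-regular sequence, and a tight one for
dense sequences. Our purpose is to prove that theorem simply. A short additional
argument then yields Conjecture~\ref{con}.

\subsection{Discussion of earlier work}

For $d$-regular graphs, the lower half of a tight sandwich was obtained in~\cite{KV}
when $\log n\ll d\ll n^{1/3}/\log^2n$, and by Dudek, Frieze, Ruci\'nski and
\v{S}ileikis~\cite{DFRS} when $\log n\ll d\ll n$. After~\cite{GIM}, both halves were
obtained for $\min\{d,n-d\}\gg(n\log n)^{3/4}$ by Klimo\v{s}ov\'a, Reiher, Ruci\'nski
and \v{S}ileikis~\cite{KRRS}, and for $\min\{d,n-d\}\gg\log^4n$ by Gao, Isaev and
McKay~\cite{GIM2}. The latter result allows $\rng(\dvec)\ll\min\{d,n-d\}/\log n$.
Behague, Il'kovi\v{c} and Montgomery~\cite{BIM} settled the regular case completely.
Gao, Isaev and P\'erez-Gim\'enez~\cite{GIP} treated regular graphs of very small or
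very large degree by way of unions of perfect matchings.

The hard part has been the upper containment for sparse sequences. In
\cite{GIM,GIM2,BIM} it is reduced to estimating the probability that a random factor
of a sparse host graph contains a given edge. This is done by switchings along
alternating walks whose length can grow with $n$. For dense sequences, \cite{GIM}
also evaluates an $n$-dimensional complex integral, which \cite{KRRS,BIM} avoid in
their settings by further switchings. Our proof needs no edge probabilities in a
sparse host graph, and its argument for the lower containment is the same for sparse
and dense sequences.

\subsection{Sandwich theorems}

Degree sequences are assumed to be graphical and, to exclude a trivial case, nonzero.
Limits are taken as $n\to\infty$, and $a\ll b$ means $a=o(b)$. An edge probability
greater than $1$ is read as $1$. Here is the theorem of Gao, Isaev and McKay.

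\begin{theorem}[{\cite[Theorem 1.5]{GIM}}]\label{thm:main}
A near-regular degree sequence $\dvec$ has a $(p_1,p_2)$-sandwich with the following
parameters, where $\eps\in(0,1)$ is any constant.
\begin{itemize}
\item[(a)] If $\D=O(\log n)$, take $p_1=0$ and $p_2=n^{-1+\eps}$.
\item[(b)] If $\log n\ll\D\ll n$, take a suitable $p_1=(1-o(1))\D/n$ and any $p_2$ with
\[
 p_2\ge n^{-1+\eps}\qquad\text{and}\qquad
 p_2\gg\frac{\D}{n}\,\frac{\log n}{\log\D}\,\log\frac n\D .
\]
\item[(c)] If $\D=\Omega(n)$, the sandwich can be taken to be tight.
\item[(d)] Suppose also that $\rng(\dvec)=O(\D/\log n)$. Then any
$p_2\gg\log^3n/(n\log\log n)$ may be used in (a), the requirement
$p_2\ge n^{-1+\eps}$ may be dropped from (b), and (c) extends to
$\D\gg n/\sqrt{\log n}$.
\end{itemize}
\end{theorem}

Sections~\ref{s:coupling}--\ref{s:spread} contain the proof, which does not use the
extra hypothesis in~(d). Beyond elementary probability, the only result we quote is
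the Chernoff bound for hypergeometric variables. Section~\ref{s:full} is not needed
for Theorem~\ref{thm:main}. It proves the following, which to our knowledge is new
for general near-regular sequences.

\begin{theorem}\label{thm:full}
Conjecture~\ref{con} is true.
\end{theorem}

\section{From embeddings to a sandwich}\label{s:coupling}

We identify graphs on $[n]$ with their edge sets, and put
\[
 N=\binom n2,\qquad M=\frac12\sum_v d_v,\qquad p=\frac\D n .
\]
For near-regular $\dvec$ we have $M/N=(1+o(1))p$. A graph $H$ is \emph{extendable} if
it lies in some graph $G$ with degree sequence $\dvec$. Let $\Pr_H$ be the uniform
distribution on all such $G$. The edges of $G\setminus H$ are \emph{hidden}. Their
number $M-|H|$ and the \emph{residual degrees} $d_v-\deg_H(v)$ depend on $H$ alone.
All error terms below are uniform over the vertices, edges and steps concerned.

For random graphs $X,Y$, write $X\preceq Y$ if they have a coupling with
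$X\subseteq Y$ a.a.s. As observed in~\cite{GIM}, the two embeddings
$\G(n,p_1)\preceq\G(n,\dvec)$ and $\G(n,\dvec)\preceq\G(n,p_2)$ together give a
sandwich: draw $G$, and then draw $G^L$ and $G^U$ from their conditional laws
given~$G$. Clearly $p_2$ may always be increased.

\subsection{The coupling procedure}

An \emph{exposure rule} generates distinct pairs $e_1,e_2,\ldots\in K_n$. Given
$e_1,\ldots,e_{i-1}$, it either stops or specifies the law $\pi_i$ of $e_i$, which
vanishes on the pairs already chosen. The next procedure runs such a rule using
independent exponential variables of mean one.

\begin{quote}
\textbf{Procedure} \textit{Clocks}. Take independent $\tau_e\sim\Exp(1)$ for
$e\in K_n$, and set $\varLambda(e)=0$ for all $e$. For $i=1,2,\ldots$, until the rule
stops:
\begin{itemize}
\item let $\xi_i$ be the minimum of $(\tau_e-\varLambda(e))/\pi_i(e)$ over all $e$
with $\pi_i(e)>0$, and let $e_i$ be the pair attaining it;
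\item replace $\varLambda$ by $\varLambda+\xi_i\pi_i$.
\end{itemize}
Return $H=\{e_1,e_2,\ldots\}$ and $\varLambda=\sum_i\xi_i\pi_i$.
\end{quote}

Let $W(s)=\{e:\tau_e\le s\}$, so that $W(s)\sim\G(n,1-\ex^{-s})$ for deterministic $s$.

\begin{lemma}\label{l:clocks}
The sequence $(e_i)$ has the law prescribed by the rule. Conditional on this
sequence, the $\xi_i$ are independent $\Exp(1)$ variables. Almost surely,
\[
 W\Bigl(\min_{e\notin H}\varLambda(e)\Bigr)\subseteq H\subseteq
 W\Bigl(\max_{e}\varLambda(e)\Bigr).
\]
\end{lemma}

\begin{proof}
Suppose that, given all $e_j,\xi_j$ with $j<i$, the differences
$\tau_f-\varLambda(f)$ of the unchosen pairs $f$ are independent $\Exp(1)$ variables.
This holds for $i=1$. The conditional probability that $e_i=e$, that $\xi_i>x$, and
that the updated difference of each other unchosen $f$ exceeds $y_f$, is
\[
 \int_x^\infty\pi_i(e)\,\ex^{-s\pi_i(e)}\prod_{f\ne e}\ex^{-s\pi_i(f)-y_f}\,ds
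 =\pi_i(e)\,\ex^{-x}\prod_{f\ne e}\ex^{-y_f}\qquad(x,y_f\ge0).
\]
Induction gives the first two claims. The last holds because, at the end,
$\tau_e=\varLambda(e)$ for $e\in H$ and $\tau_e>\varLambda(e)$ for $e\notin H$.
\end{proof}

\subsection{Proof techniques and their sources}

We expose the edges of $G$ in random order until the residual degrees are about $r$,
where $\log n\ll r\ll\D$. Up to this point each new edge is almost uniform, so the
exposed graph lies between two binomial graphs of density $(1+o(1))p$. In the sparse
case it remains to cover the hidden edges. They form a vanishing fraction of $G$, so
we can afford to be wasteful. We show that they are \emph{spread}, which is a crude
upper bound on subgraph probabilities. A spread graph can be covered, \emph{with its
distribution preserved}, at the cost of a factor $O(\log n)$ in density. This
observation replaces the long switchings of earlier proofs.

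Exposure in random order goes back to \cite{KV,DFRS}. Passing to complements is
from~\cite{GIM}, and covering the last edges in a separate round is from~\cite{GIM2}.
As in~\cite{KRRS,BIM}, we use the fact that a very likely property of $G$ holds for
most completions of a typical exposed graph. Procedure \textit{Clocks} is a finite
version of the soft local times of Popov and Teixeira~\cite{PT}. The trade in
Section~\ref{s:trade} is the shuffling of Cook~\cite{Cook}, also known as the
Curveball move (see~\cite{CBS}); a related operation controls common neighbourhoods
in~\cite{Cook2}. Lemma~\ref{l:switch} is a standard bound in the manner of
McKay~\cite{McKay}.

Lemma~\ref{l:spread} is a coupling form of the spread lemma of Alweiss, Lovett, Wu and
Zhang~\cite{ALWZ} and Frankston, Kahn, Narayanan and Park~\cite{FKNP}; see
Tran~\cite{Tran} for related coupling questions. The resampling in its proof, and its
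iteration, are due to Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}, following
Rao~\cite{Rao} and Tao~\cite{Tao}. We keep track of the marginal law, and use Jensen's
inequality in place of a truncated second moment.

\section{The embedding theorem and proof of Theorem~\ref{thm:main}}\label{s:embed}

\begin{theorem}[Embedding theorem]\label{thm:embed}
Let $\dvec$ be near-regular.
\begin{itemize}
\item[(a)] If $\D\gg\log n$ and $1-p=\Omega(1)$, then $\G(n,p_1)\preceq\G(n,\dvec)$
for some $p_1=(1-o(1))p$.
\item[(b)] If $\log n\ll\D\ll n$, then $\G(n,\dvec)\preceq\G(n,p_2)$ for some
\[
 p_2=(1+o(1))p+O(n^{-1}\log^{5/2}n).
\]
\item[(c)] If $\D=O(\log n)$, then $\G(n,\dvec)\preceq\G(n,p_2)$ for some
$p_2=O(n^{-1}\log^2n)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) and the first claim of (d) follow from Theorem~\ref{thm:embed}(c).

If $\log n\ll\D\ll n$ then, treating $\D\le\log^3n$ and $\D>\log^3n$ separately,
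\[
 \frac{\D}{n}\,\frac{\log n}{\log\D}\,\log\frac n\D
 =\Omega\Bigl(p+\frac{\log^3n}{n\log\log n}\Bigr).
\]
So Theorem~\ref{thm:embed}(a,b) gives part (b) and the second claim of (d).

For the rest, we show that \emph{a tight sandwich exists whenever $\D\ge\log^3n$}.
Let $\eps_n$ be the infimum of those $\eps$ for which some coupling with densities
$(1\pm\eps)p$ fails with probability at most $\eps$. We must show $\eps_n\to0$, so we
may pass to subsequences and assume that $p$ converges. The complement of
$\G(n,\dvec)$ is $\G(n,\dvec')$, where $d'_v=n-1-d_v$, and its maximum degree is
$\D'=n-1-\D+\rng(\dvec)=(1-p+o(1))n$. If $\D'\ge1$ then $\dvec'$ is near-regular,
since $2\D'\ge n-\D$ and $n-\D'\ge(1-o(1))\D$.

If $p\to0$, apply Theorem~\ref{thm:embed}(a,b). If $\lim p\in(0,1)$, apply
Theorem~\ref{thm:embed}(a) to both $\dvec$ and $\dvec'$, and take complements in the
second embedding. If $p\to1$, set $p_2=1$. Along a further subsequence, either
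$\D'=0$ or one of Theorem~\ref{thm:embed}(b,c) applies to $\dvec'$. In each case
$\G(n,\dvec')\preceq\G(n,q)$ for some $q=o(1)$, and we take $p_1=1-q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:embed}}\label{s:proof}

We use two lemmas, proved in Sections~\ref{s:trade} and~\ref{s:spread} respectively.
For the first, order the edges of $G\sim\G(n,\dvec)$ uniformly at random, and let
$H_i$ consist of the first $i$ of them. Given these edges and their order, $G$ has
law $\Pr_{H_i}$.

\begin{lemma}\label{l:edge}
Let $\dvec$ be near-regular, $1-p=\Omega(1)$ and $\log n\ll r\ll\D$. Put
$\ell=\lfloor(1-r/\D)M\rfloor$. Then a.a.s.\ all residual degrees of $H_\ell$ are
$(1+o(1))r$, and
\[
 \Pr_{H_i}(e\in G)=(1+o(1))\frac{M-i}{N-i}
 \qquad\text{for all $0\le i\le\ell$ and $e\notin H_i$.}
\]
\end{lemma}

\begin{lemma}\label{l:cover}
Let $\D=o(n)$, and let $k$ be an integer with $1\le k\le\log^2n$. There is
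$q=O(kn^{-1}\log n)+o(p)$ with the following property. If $H$ is extendable, its
residual degrees are at most $k$, and $M-|H|\ge nk/8$, then $G\sim\Pr_H$ can be
coupled with $W\sim\G(n,q)$ so that $G\setminus H\subseteq W$ with probability at
least $1-1/n$.
\end{lemma}

Part (c) of Theorem~\ref{thm:embed} is Lemma~\ref{l:cover} with $H=\emptyset$ and
$k=\D$. For the other parts, set
\[
 r=\min\bigl\{\sqrt{\D\log n},\ \log^{3/2}n\bigr\},\qquad \lambda=-\log(1-p),
\]
and note that $\log n\ll r\ll\D$.

\subsection{Lower embedding}

Run \textit{Clocks} for $\ell$ steps with the rule that describes the random order
above, namely
\[
 \pi_i(e)=\frac{\Pr_{H_{i-1}}(e\in G)}{M-i+1}\qquad(e\notin H_{i-1}).
\]
The output $H$ is distributed as $H_\ell$. Put
$\sigma=\sum_{i=1}^\ell\xi_i/(N-i+1)$. By Lemma~\ref{l:edge}, a.a.s.\
$\varLambda(e)\le(1+o(1))\sigma$ for all $e$, and $\varLambda(e)\ge(1-o(1))\sigma$ for
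all $e\notin H$. Since $\ell=(1+o(1))pN\to\infty$ and $1-p=\Omega(1)$,
\[
 \E\sigma=\log\frac N{N-\ell}+O(1/N)=(1+o(1))\lambda,\qquad
 \operatorname{Var}\sigma=O(\ell/N^2)=o(\lambda^2).
\]
Chebyshev's inequality and Lemma~\ref{l:clocks} now give a deterministic $\eta=o(1)$
such that a.a.s.
\begin{equation}\label{eq:first}
 W((1-\eta)\lambda)\subseteq H\subseteq W((1+\eta)\lambda).
\end{equation}
The outer graphs are binomial, with densities $1-(1-p)^{1\mp\eta}=(1+o(1))p$. Drawing
$G$ from $\Pr_H$ gives $G\sim\G(n,\dvec)$ with $H\subseteq G$, and proves (a).

\subsection{Upper embedding}\label{s:upper}

Let $\D\ll n$ and $k=\lceil2r\rceil$. By Lemma~\ref{l:edge}, $H$ a.a.s.\ satisfies the
hypotheses of Lemma~\ref{l:cover}. Condition on the whole run of \textit{Clocks}. If
$H$ satisfies these hypotheses, draw $(G,W)$ from the coupling of that lemma.
Otherwise draw $G\sim\Pr_H$ and $W\sim\G(n,q)$ independently. Again
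$G\sim\G(n,\dvec)$. The conditional law of $W$ is always the same, so $W$ is
independent of $W((1+\eta)\lambda)$. Their union is therefore binomial, with density
at most
\[
 (1+o(1))p+q=(1+o(1))p+O(n^{-1}\log^{5/2}n).
\]
By \eqref{eq:first} it a.a.s.\ contains $G$. This proves (b).\qed

\section{Switchings}

\subsection{Trades and the proof of Lemma~\ref{l:edge}}\label{s:trade}

If $Y$ is hypergeometric with $\E Y\le a$, and $0<\eps\le1$, then
\cite[Theorems 2.1 and 2.10]{JLR}
\begin{equation}\label{eq:chernoff}
 \Pr(|Y-\E Y|\ge\eps a)\le2\,\ex^{-\eps^2a/3}.
\end{equation}
In particular, if $a\gg\log n$ then $Y=\E Y+o(a)$ with probability
$1-n^{-\omega(1)}$. We say that such an event holds \emph{with very high probability}
(w.v.h.p.), and take union bounds over polynomially many of them without comment.

Let $H$ be extendable and $G\sim\Pr_H$. For distinct vertices $u,v$ define
\[
 X_{uv}=\{z\notin\{u,v\}: uz\in G\setminus H,\ vz\notin G\},\qquad
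 D=X_{uv}\cup X_{vu}.
\]
No edge of $H$ joins $\{u,v\}$ to $D$. Condition on $D$ and on all edges of $G$ other
than those between $\{u,v\}$ and $D$; we call this information the \emph{$uv$-class}
of $G$. It determines $|X_{uv}|$ and $|X_{vu}|$, through the degrees of $u$ and $v$.
Every division of $D$ between $u$ and $v$ with these sizes gives exactly one graph in
the class. Hence
\begin{equation}\label{eq:trade}
 \text{given the $uv$-class, $X_{uv}$ is a uniformly random subset of $D$ of fixed size.}
\end{equation}

\emph{Step 1: common neighbours.} Let $G\sim\G(n,\dvec)$, and let $c(u,w)$ be the
number of common neighbours of $u$ and $w$. We claim that w.v.h.p.
\begin{equation}\label{eq:codeg}
 c(u,w)=p\D+o(\D)\qquad\text{for all }u\ne w.
\end{equation}
Take distinct $u,v,w$ and $H=\emptyset$, and condition on the $uv$-class. This fixes
the set $T$ of neighbours of $w$ in $D$. With $Y=|T\cap X_{uv}|$ we have
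\[
 c(u,w)-c(v,w)=2Y-|T|+O(1).
\]
By \eqref{eq:trade}, $Y$ is hypergeometric with mean at most $\D$. Since
$|X_{uv}|-|X_{vu}|=d_u-d_v$ and $T\subseteq D$, we have
$\bigl|2\E Y-|T|\bigr|\le|d_u-d_v|=o(\D)$. So w.v.h.p.\ $c(u,w)-c(v,w)=o(\D)$ for all
distinct $u,v,w$. This proves \eqref{eq:codeg}, because the average of $c(v,w)$ over
$v\ne w$ is
\[
 \frac1{n-1}\sum_{z:\,wz\in G}(d_z-1)=(1+o(1))p\D .
\]

\emph{Step 2: the exposed graphs are typical.} Fix $G$ satisfying \eqref{eq:codeg}.
Any two vertices $u,v$ have $(1-p)^2n+o(n)>0$ common non-neighbours outside
$\{u,v\}$. Over the random order of the edges, the size of the set $X_{uv}$ defined
by $H=H_i$ is hypergeometric with mean
\[
 (1-i/M)\bigl(d_u-c(u,v)+O(1)\bigr)=(1+o(1))(1-i/M)(1-p)\D .
\]
For $i\le\ell$ this is $\Omega(r)$, and $r\gg\log n$. Similarly, each residual degree
of $H_\ell$ is hypergeometric with mean $(1+o(1))r$. By \eqref{eq:chernoff}, w.v.h.p.\
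all these variables are asymptotic to their means. This proves the assertion about
residual degrees.

Call $(G,H)$ \emph{balanced} if all distinct $u,v$ have a common non-neighbour in $G$
and satisfy $|X_{uv}|\le(1+\eps)|X_{vu}|$. We have shown that, for a suitable
$\eps=o(1)$ and each $i\le\ell$, the pair $(G,H_i)$ is balanced with probability at
least $1-n^{-6}$. By Markov's inequality and a union bound over at most $n^2$ values
of $i$, a.a.s.\ every $H\in\{H_0,\ldots,H_\ell\}$ satisfies
\begin{equation}\label{eq:typical}
 \Pr_H\bigl((G,H)\text{ is not balanced}\bigr)\le n^{-3}.
\end{equation}

\emph{Step 3: edge probabilities.} Fix such an $H=H_i$ and write $f(e)=\Pr_H(e\in G)$.
Let $uw,vw\notin H$ with $u\ne v$, and condition on the $uv$-class. If $w\notin D$,
then $G$ contains both of $uw,vw$ or neither. If $w\in D$, then by \eqref{eq:trade}
their probabilities are $|X_{uv}|/|D|$ and $|X_{vu}|/|D|$. By \eqref{eq:typical}, the
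classes with $|X_{uv}|>(1+\eps)|X_{vu}|$ have total probability at most $n^{-3}$.
Therefore
\[
 f(uw)\le(1+\eps)f(vw)+n^{-3}.
\]
Now take any $xy,x'y'\notin H$, labelled so that $x\ne x'$. Some completion of $H$ is
balanced, so $x$ and $x'$ have a common non-neighbour $z$ in $H$. In the list
$xy,xz,x'z,x'y'$, consecutive pairs share a vertex, whence
\[
 f(xy)\le(1+\eps)^3f(x'y')+4n^{-3}.
\]
The average of $f$ over the pairs outside $H$ is $(M-i)/(N-i)\ge n^{-2}$. Thus each of
these values of $f$ is $1+o(1)$ times the average.\qed

\subsection{An upper bound for sparse sequences}

\begin{lemma}\label{l:switch}
Let $H$ be extendable with residual degrees at most $k$, where $k\ge1$. If
$m=M-|H|\ge4\D k$, then $\Pr_H(uv\in G)\le k^2/m$ for every $uv\notin H$.
\end{lemma}

\begin{proof}
Given a completion $G$ of $H$ containing $uv$, choose an ordered pair $(a,b)$ such
that $ab$ is hidden, $a$ is neither equal nor adjacent to $u$, and $b$ is neither
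equal nor adjacent to~$v$. There are at least $2m-2(\D+1)k\ge m$ choices. Replacing
$uv,ab$ by $ua,vb$ gives another completion of $H$. Each completion arises in at most
$k^2$ ways, since $ua$ and $vb$ must be among its hidden edges. Double counting gives
the bound.
\end{proof}

\section{Spread graphs}\label{s:spread}

A random graph $A$ on $[n]$ is \emph{$\kappa$-spread} if
$\Pr(S\subseteq A)\le\kappa^{|S|}$ for every $S\subseteq K_n$.

\begin{lemma}\label{l:spread}
Let $A$ be $\kappa$-spread, where $0<\kappa<1/5$. For every integer $j\ge0$, there is
a coupling of $A$ with $W\sim\G(n,1-(1-5\kappa)^j)$ such that
$\E|A\setminus W|\le2^{-j}\E|A|$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $\mu$ be the law of $A$ and
let $\rho=5\kappa$. Take $V\sim\G(n,\rho)$ independent of $A$, and put $F=A\cup V$.
Given $A$ and $V$, draw $A'$ from the conditional law of $A$ given $F$. Then $A'$ has
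law $\mu$, and $A'\subseteq F$, so
\begin{equation}\label{eq:fragment}
 A'\setminus V\subseteq A\cap A'.
\end{equation}

For fixed graphs $B\subseteq C$ we have $\Pr(A=B,\,F=C)=\mu(B)\rho^{-|B|}\Pr(V=C)$.
Setting $Z(C)=\sum_{B\subseteq C}\mu(B)\rho^{-|B|}$, we obtain
\[
 \Pr(F=C)=Z(C)\,\Pr(V=C),\qquad
 \Pr(A'=B\mid A,V)=\frac{\mu(B)\rho^{-|B|}\boldsymbol 1_{B\subseteq F}}{Z(F)} .
\]
The first identity gives $\E[1/Z(F)]\le1$, so $\E\log_2Z(F)\ge0$ by Jensen's
inequality. The second, with $\Pr(B\subseteq F\mid A)=\rho^{|B\setminus A|}$, gives
\begin{align*}
 \E\bigl[Z(F)\,2^{|A\cap A'|}\bigm|A\bigr]
 &=\sum_B\mu(B)(2/\rho)^{|A\cap B|}
 \le\sum_{S\subseteq A}(2/\rho)^{|S|}\sum_{B\supseteq S}\mu(B)\\
 &\le(1+2\kappa/\rho)^{|A|}=(7/5)^{|A|}\le2^{|A|/2}.
\end{align*}
Taking logarithms, using Jensen's inequality and averaging over $A$, we conclude that
\begin{equation}\label{eq:half}
 \E|A\cap A'|\le\E|A\cap A'|+\E\log_2Z(F)\le\tfrac12\E|A|.
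\end{equation}

Conditional on $V$, the graph $A'\setminus V$ is $\kappa$-spread, because it lies in
$A$ and $A$ is independent of $V$. For each value of $V$, use the induction hypothesis
to couple $A'\setminus V$ with $W'\sim\G(n,1-(1-\rho)^{j-1})$. The conditional law of
$W'$ does not depend on $V$, so $W=V\cup W'$ has the required distribution. By
\eqref{eq:fragment} and \eqref{eq:half},
\[
 \E|A'\setminus W|\le2^{-(j-1)}\E|A'\setminus V|\le2^{-j}\E|A|.
\]
Since $A'$ has law $\mu$, the pair $(A',W)$ is the desired coupling.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:cover}]
Put $m=M-|H|$ and $\delta=32p=o(1)$, so that $4\D k\le\delta m$. We claim that
$G\setminus H$ is $\kappa$-spread for $\kappa=(22k/n)^{1-\delta}$. It suffices to
consider $S$ disjoint from $H$ such that $H\cup S$ is extendable; in particular
$|S|\le m$. Let $s=\min\{|S|,m-4\D k\}\ge(1-\delta)|S|$. Add $s$ edges of $S$ to $H$
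one at a time, applying Lemma~\ref{l:switch} before each addition. As
$\prod_{i=0}^{s-1}(m-i)\ge(m!)^{s/m}\ge(m/\ex)^s$, we get
\[
 \Pr_H(S\subseteq G)\le\prod_{i=0}^{s-1}\frac{k^2}{m-i}
 \le\Bigl(\frac{\ex k^2}{m}\Bigr)^s\le\Bigl(\frac{22k}n\Bigr)^s\le\kappa^{|S|}.
\]
Apply Lemma~\ref{l:spread} with $j=\lceil3\log_2n\rceil$. The expected number of
uncovered hidden edges is at most $1/n$, and the density of $W$ is
\[
 q\le5\kappa j=O\bigl(n^{32p}\,kn^{-1}\log n\bigr).
\]
If $p\le1/\log n$ then $n^{32p}=O(1)$. Otherwise $q\le n^{-1+o(1)}=o(p)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:full}}\label{s:full}

By Section~\ref{s:embed}, only the upper embedding for $\log n\ll\D<\log^3n$ remains.
Take $r$ as in Section~\ref{s:proof}, and fix an extendable $H$ whose residual degrees
are all $(1+o(1))r$. By \eqref{eq:first} and the argument of Section~\ref{s:upper}, it
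is enough to show that $G\setminus H\preceq\G(n,o(p))$ under $\Pr_H$, uniformly
in~$H$. To do so, we lower the residual degrees to at most $r/\log n$ before using
Lemma~\ref{l:cover}.

\subsection{Specifying the exposure rule}

Let $K$ be the least power of two with $K\ge1.1r$, and let $k_*$ be the greatest power
of two with $k_*\le r/\log n$. Note that $k_*\to\infty$. We continue the exposure in
stages $k=K,K/2,\ldots,2k_*$. Stage $k$ begins with residual degrees at most $k$ and
with some number $m_k$ of hidden edges. It has two parts.
\begin{itemize}
\item[(1)] Expose $\lceil m_k/2\rceil$ hidden edges, one at a time, each chosen
uniformly.
\item[(2)] While some residual degree exceeds $k/2$, take the first vertex $v$ where
this happens and expose a uniformly chosen hidden edge at $v$. Call this a \emph{step
at $v$}.
\end{itemize}
Let $m_{k_*}$ be the final number of hidden edges. The number of choices at each step
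is determined by the sequence exposed so far. Hence, given that sequence, $G$ has law
$\Pr_{H'}$, where $H'$ is the current exposed graph (including $H$). We thus have an
exposure rule, which we run with a fresh copy of \textit{Clocks}.

We first show that a.a.s.
\begin{equation}\label{eq:many}
 m_k\ge nk/8\qquad\text{for all }k=K,K/2,\ldots,k_* .
\end{equation}
Condition on the history before stage $k$. After part (1), each residual degree is
hypergeometric with mean at most $k/2$ and variance at most $k/4$. Its expected excess
over $k/2$ is therefore at most $\sqrt k/2$, so part (2) has at most $n\sqrt k/2$
steps in expectation. It follows that
\[
 \frac{m_k}{nk}-\frac{m_{k/2}}{nk/2}=\frac2{nk}\Bigl(\frac{m_k}2-m_{k/2}\Bigr)
\]
is nonnegative and has expectation at most $2/\sqrt k$. The sum of these expectations
over all stages is $O(k_*^{-1/2})=o(1)$. Since $m_K=(1+o(1))nr/2\ge nK/5$, Markov's
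inequality gives~\eqref{eq:many}.

\subsection{Completing the embedding}

Condition on an exposed sequence satisfying \eqref{eq:many}. Throughout stage $k$,
the number $m$ of hidden edges is at least $nk/16\ge4\D k$, so Lemma~\ref{l:switch}
applies. In part (1) it gives $\pi_i(e)\le k^2/m^2\le256/n^2$. In a step at $v$ it
gives $\pi_i(e)\le(k^2/m)/(k/2)\le32/n$, while $\pi_i(e)=0$ unless $v\in e$.

There are at most $nK$ steps altogether, and at most $K$ steps at any one vertex. A
sum of at most $s$ independent $\Exp(1)$ variables exceeds $2s$ with probability at
most $(2/\ex)^s$, since $\E\ex^{\xi_i/2}=2$. As $K\gg\log n$, a union bound over the
vertices shows that a.a.s.
\[
 \max_e\varLambda(e)\le\frac{256}{n^2}\cdot2nK+2\cdot\frac{32}n\cdot2K=\frac{640K}n .
\]
By Lemma~\ref{l:clocks}, the newly exposed edges a.a.s.\ lie in $W(640K/n)$, a
binomial graph of density $O(r/n)=o(p)$.

By \eqref{eq:many}, Lemma~\ref{l:cover} a.a.s.\ applies to the final exposed graph
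with $k=k_*$. As in Section~\ref{s:upper}, it covers the edges still hidden by an
independent binomial graph of density $O(k_*n^{-1}\log n)+o(p)=o(p)$. The union of
the two binomial graphs a.a.s.\ contains $G\setminus H$, as required.\qed

\begin{thebibliography}{99}\small

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the
sunflower lemma, \emph{Ann. of Math.} \textbf{194} (2021), 795--815.

\bibitem{BIM} N. Behague, D. Il'kovi\v{c} and R. Montgomery, A proof of the Kim--Vu
sandwich conjecture, arXiv:2510.20765.

\bibitem{CBS} C. J. Carstens, A. Berger and G. Strona, A unifying framework for fast
randomization of ecological networks with fixed (node) degrees, arXiv:1609.05137.

\bibitem{Cook2} N. A. Cook, Discrepancy properties for random regular digraphs,
arXiv:1410.5595.

\bibitem{Cook} N. A. Cook, On the singularity of adjacency matrices for random regular
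digraphs, arXiv:1411.0243.

\bibitem{DFRS} A. Dudek, A. Frieze, A. Ruci\'nski and M. \v{S}ileikis, Embedding the
Erd\H{o}s--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity,
\emph{J. Combin. Theory Ser. B} \textbf{122} (2017), 719--740.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus
fractional expectation-thresholds, \emph{Ann. of Math.} \textbf{194} (2021), 475--495.

\bibitem{GIM} P. Gao, M. Isaev and B. D. McKay, Sandwiching random regular graphs
between binomial random graphs, arXiv:1906.02886.

\bibitem{GIM2} P. Gao, M. Isaev and B. D. McKay, Kim--Vu's sandwich conjecture is true
for $d\gg\log^4n$, arXiv:2011.09449.

\bibitem{GIP} P. Gao, M. Isaev and X. P\'erez-Gim\'enez, Sandwiching between random
regular graphs and Erd\H{o}s--R\'enyi graphs: configuration model and unions of
perfect matchings, arXiv:2510.21472.

\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley,
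2000.

\bibitem{KV} J. H. Kim and V. H. Vu, Sandwiching random graphs: universality between
random graph models, \emph{Adv. Math.} \textbf{188} (2004), 444--469.

\bibitem{KRRS} T. Klimo\v{s}ov\'a, C. Reiher, A. Ruci\'nski and M. \v{S}ileikis,
Sandwiching biregular random graphs, arXiv:2010.15751.

\bibitem{McKay} B. D. McKay, Subgraphs of random graphs with specified degrees,
\emph{Congr. Numer.} \textbf{33} (1981), 213--223.

\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of
the spread lemma, arXiv:2209.11347.

\bibitem{PT} S. Popov and A. Teixeira, Soft local times and decoupling of random
interlacements, \emph{J. Eur. Math. Soc.} \textbf{17} (2015), 2545--2593.

\bibitem{Rao} A. Rao, Coding for sunflowers, \emph{Discrete Analysis} (2020), Paper 2.

\bibitem{Tao} T. Tao, The sunflower lemma via Shannon entropy, blog post, 2020.

\bibitem{Tran} T. Tran, Fractional expectation thresholds and the ``second''
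Kahn--Kalai conjecture, arXiv:2609.20546.

\end{thebibliography}
\end{document}
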